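\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\makeatletter
\@addtoreset{paragraph}{section}
\makeatother
\renewcommand{\theparagraph}{\thesection\Alph{paragraph}}
\numberwithin{equation}{section}

\newtheorem{proposition}{\textsc{Proposition}}[section]
\newtheorem{theorem}[proposition]{\textsc{Theorem}}
\newtheorem{lemma}[proposition]{\textsc{Lemma}}
\newtheorem{corollary}[proposition]{\textsc{Corollary}}
\newenvironment{proof}{\par\smallskip\noindent\emph{Proof.}\ }{\ \rule{6pt}{6pt}\par\medskip}

\newcommand{\de}[1]{\textsc{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cm}{\mathcal M}
\newcommand{\ck}{\mathcal K}
\newcommand{\co}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fc}{\mathfrak c}
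\newcommand{\ci}{\mathrm i}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{\bf Mirror Symmetry for Real Character Varieties\\ of Orbifold Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is about the topology of spaces of representations of Fuchsian groups, and of fundamental groups of punctured surfaces, in \emph{real} semisimple Lie groups. We show that, for generic regular local monodromy, these spaces satisfy Langlands duality. The character varieties of the real forms in an inner class of a complex semisimple group $G$, taken together, have the same stringy Betti numbers as those of the corresponding real forms of the dual group $\wh G$. This holds for every $G$, every inner class and every genus, and there is a similar duality for cyclic Higgs bundles of every order.

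There are several reasons to want such a result.
\begin{enumerate}
\item Nasatyr and Steer \cite{NS}, following Hitchin \cite{Hi87}, realised the $SU(2)$- and $SL_2(\R)$-representations of a Fuchsian group as the fixed points of an involution on a moduli space of orbifold Higgs bundles, and described each component. In higher rank the Morse theory soon becomes difficult. It has given the Betti numbers for $U(2,1)$ \cite{Lo} and results on components for $U(p,q)$ \cite{GLM}, but one would like statements that apply to all real groups at once.
\item For \emph{complex} groups such a statement is the topological mirror symmetry of Hausel and Thaddeus \cite{HT}. It was proved for $SL_r$ and $PGL_r$ by Groechenig, Wyss and Ziegler \cite{GWZ1}. See also \cite{GWZ2,LW,MS} and, for parabolic versions, \cite{GO,Sh,WWW}.
\item Real character varieties have so far entered mirror symmetry as Lagrangian branes, whose mirrors are expected to be hyperholomorphic sheaves \cite{Hi16,BSch,BGH}. We know of no earlier statement, or conjecture, comparing the cohomology of the real character varieties on the two sides.
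\item The individual real components change, and may disappear, as the rotation numbers at the cone points vary. It is natural to ask what is conserved.
\end{enumerate}

Let $\cm$ be a moduli orbifold of stable parabolic $G$-Higgs bundles. Given a root of unity $\zeta=e^{2\pi\ci\epsilon}$, with $0\le\epsilon<1$, and a diagram automorphism $\theta$ of $G$, consider the symmetry
\[
\sigma(E,\phi)=(\theta E,\ \zeta\,\theta\phi).
\]
Real forms correspond to $\zeta=-1$ and $\theta^2=1$. Let $Z$ run through the components of the fixed locus of $\sigma$, in the orbifold sense. Let $2\delta(Z)$ be the number of eigenvalues of $\sigma$ along $Z$ with argument in $(2\pi\epsilon,2\pi)$, and put
\[
H^k_\sigma(\cm)=\bigoplus_Z H^{k-2\delta(Z)}(Z,\C).
\]
When $\cm$ is a manifold and $\sigma$ is a real involution, this is just the cohomology of the real character varieties. Our main result, Theorem \ref{th:main}, says that
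\[
\dim H^k_\sigma(\cm)=\dim H^k_\sigma(\wh\cm)\qquad\text{for all }k,
\]
where $\wh\cm$ is a moduli orbifold for $\wh G$. The parabolic weights and the degrees on the two sides can be chosen independently. The equality comes from an isomorphism of complexes on the $\sigma$-fixed part of the Hitchin base, and for Fuchsian groups it holds for Hodge numbers as well.

The known proofs of mirror symmetry do not apply to the fixed loci themselves, since these are not dual torus fibrations. Many of their components lie entirely over the discriminant; the component of unitary representations, for instance, is mapped to a point. Instead we use $\sigma$ to twist the \emph{whole} Hitchin system by a totally ramified extension of a local field. The integral points of the twisted system specialise exactly to the fixed locus, while its generic fibres are still dual abelian varieties of full dimension.

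The first section fixes our conventions on fixed loci in orbifolds. The second introduces the moduli spaces (\S\ref{su:moduli}) and states the main theorem (\S\ref{su:main}).

The third section contains the twisting argument. Its result, Theorem \ref{th:abstract}, concerns any pair of dual abelian fibrations with trivial canonical bundles and a common symmetry. The fourth section checks the hypotheses of that theorem for the Hitchin map. We let the residues of the Higgs field vary, so that the generic cameral curve is unramified at the marked points. No case of low genus then needs separate treatment.

The last section returns to representations. The total stringy cohomology of the real character varieties of a Fuchsian group is independent of the generic rotation numbers (Corollary \ref{co:indep}). For the split inner class of type $A$ the duality is an equality of ordinary Betti numbers (Corollary \ref{co:split}). For $p+q$ an odd prime we find a closed formula for the variant cohomology of the $SU(p,q)$-character varieties (Theorem \ref{th:prime}). In \S\ref{su:two} we check the main theorem in rank 2 against the description in \cite{NS}.

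We do not treat surfaces without marked points or irregular isotropy at the marked points. Nor do we obtain a formula for the Betti numbers of a single real form.

\emph{Sources.} The comparison of dual Hitchin systems by non-archimedean volumes is due to Groechenig, Wyss and Ziegler \cite{GWZ1,GWZ2}, and for $\sigma=1$ our argument is essentially theirs. The appearance of ages in the volumes of twisted arcs goes back to Denef and Loeser \cite{DL} and Yasuda \cite{Ya}. The duality of generic Hitchin fibres is a theorem of Donagi and Pantev \cite{DP} (see also \cite{CZ}); we include a proof of the form that we need.

\section{Orbifolds with a Symmetry}\label{se:orb}

Here an \de{orbifold} is a smooth, separated, equidimensional Deligne--Mumford stack of finite type over $\C$ with quasi-projective coarse space. Throughout this section $\cm$ is an orbifold and $\sigma$ is an automorphism of $\cm$ with $\sigma^m\cong\mathrm{id}$.

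\paragraph{Sectors.}
The \de{fixed stack} $\Fix(\sigma)$ classifies pairs $(x,\gamma)$, where $x$ is a point of $\cm$ and $\gamma:\sigma x\to x$ is an isomorphism. It is a pull-back of the diagonal and so is finite over $\cm$.

Given $(x,\gamma)$, the composite $\sigma_\gamma=\gamma\circ\sigma$ acts on the universal deformation space of $x$. Its $m$th power is induced by an automorphism of $x$. So its order divides $m|\Aut x|$, and it is linear in suitable coordinates. Near $(x,\gamma)$ the stack $\Fix(\sigma)$ is a finite quotient of the fixed subspace of $\sigma_\gamma$, and hence it is smooth.

A \de{sector} is the coarse space $Z$ of a connected component of $\Fix(\sigma)$. It is a quasi-projective variety with finite quotient singularities. Write the eigenvalues of $\sigma_\gamma$ on $T_x\cm$ as $e^{2\pi\ci\eta_j}$ with $0\le\eta_j<1$. They depend only on the sector, and we set $\age(Z)=\sum_j\eta_j$.

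If $\cm=[M/\Gamma]$, with $\Gamma$ a finite abelian group commuting with $\sigma$, then the sectors are the components of the spaces $M^{\gamma\sigma}/\Gamma$ for $\gamma\in\Gamma$.

\paragraph{Stringy Cohomology.}\label{su:stringy}
Suppose that $\cm$ has a \de{volume form} $\omega$, by which we mean a nowhere-zero algebraic form of top degree. Suppose also that $\sigma^*\omega=e^{2\pi\ci c}\omega$ for a chosen $c\in\Q$. Then the \de{shift} $\delta(Z)=\age(Z)-c$ is an integer. Given a proper $\sigma$-equivariant map $h:\cm\to A$ to a variety, each sector has a proper map $h_Z:Z\to A^\sigma$. We define
\begin{equation}\label{eq:stringy}
\cR_\sigma(\cm)=\bigoplus_Z Rh_{Z*}\C[-2\delta(Z)],\qquad
H^k_\sigma(\cm)=H^k(A^\sigma,\cR_\sigma(\cm))=\bigoplus_ZH^{k-2\delta(Z)}(Z,\C).
\end{equation}
A class of Hodge type $(p,q)$ on $Z$ is counted with type $(p+\delta(Z),q+\delta(Z))$.

Now let $\cm$ have dimension $2N$ and a symplectic form $\Omega$ with $\sigma^*\Omega=e^{2\pi\ci\epsilon}\Omega$, where $0\le\epsilon<1$. In this case we always take $\omega=\Omega^N$ and $c=N\epsilon$. The form $\Omega$ pairs the exponent $\eta$ with $\epsilon-\eta$ if $\eta\le\epsilon$, and with $1+\epsilon-\eta$ otherwise. Therefore
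\begin{equation}\label{eq:shift}
2\delta(Z)=\#\{j:\eta_j>\epsilon\}.
\end{equation}
In particular, if $\epsilon=\frac12$ and $\sigma_\gamma^2=1$ then the sector is Lagrangian and its shift is zero.

\section{Parabolic Higgs Bundles}\label{se:higgs}

From now on $X$ is a compact Riemann surface of genus $g$, with canonical bundle $K$. We fix a reduced divisor $D=p_1+\dots+p_n$ with $n\ge1$ and $2g-2+n>0$, and put $L=K(D)$.

Let $G$ be a connected complex semisimple group with a pinning $(T\subset B,\dots)$, Weyl group $W$ and cocharacter lattice $\Lambda$. Put $\ft=\Lambda\otimes\C$ and
\[
N=(g-1)\dim G+n\dim G/B .
\]
Objects attached to the Langlands dual group $\wh G$ carry a hat, so that $\wh\Lambda=\Hom(\Lambda,\Z)$. We identify $\ft$ with $\wh\ft=\ft^*$ by the Killing form.

\paragraph{The Moduli Space.}\label{su:moduli}
A \de{parabolic Higgs bundle} consists of a $G$-bundle $E$ on $X$, a reduction of $E_{p_i}$ to $B$ for each $i$, and a section $\phi$ of $\ad E\otimes L$ whose residue at $p_i$ lies in the corresponding Borel subalgebra. The images of the residues in $\ft$ give a point $\lambda=(\lambda_i)\in\ft^n$, which we simply call the \de{residue}. The \de{degree} is the topological type $d\in\pi_1(G)$ of $E$.

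A system of \de{weights} $\alpha=(\alpha_i)$ is an $n$-tuple of rational points in the interior of the fundamental alcove. It defines stability and semistability in the usual way, by the parabolic degrees of $\phi$-invariant parabolic reductions \cite{BGM}. For $\lambda=0$ we obtain the Higgs bundles on an orbifold Riemann surface with isotropy $\exp(2\pi\ci\alpha_i)$ at $p_i$, as in \cite{NS,BS}.

We call $(\alpha,d)$ \de{generic} for $\lambda$ if semistability implies stability for all objects of degree $d$ with residue in some Zariski neighbourhood $U$ of $\lambda$. There is a simple sufficient condition. Let $\chi$ generate the character group of a standard maximal parabolic subgroup. If there is a $\phi$-invariant reduction to that subgroup of parabolic degree zero, then the residue theorem and the integrality of degrees give
\begin{equation}\label{eq:wall}
\sum_i\chi(w_i\lambda_i)=0\qquad\text{and}\qquad\sum_i\chi(w_i\alpha_i)\in\Z
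\end{equation}
for some $w_i\in W$. So it is enough that (\ref{eq:wall}) should have no solutions.

Let $\fc=\ft/W$, with homogeneous coordinates of degrees $e_j\ge2$. The residue trivialises $L$ at each $p_i$, and we define the \de{Hitchin base} to be
\[
A=\Big\{(a,\lambda)\in\bigoplus_jH^0(L^{e_j})\times\ft^n\ :\ a(p_i)=[\lambda_i]\in\fc\text{ for all }i\Big\}.
\]
Since $H^1(L^{e_j}(-D))=H^1(KL^{e_j-1})=0$, this is a bundle of affine spaces over $\ft^n$. By Riemann--Roch its fibres $A_\lambda$ have dimension $N$. The invariant polynomials of $\phi$, together with the residue, define the \de{Hitchin map} $h$ to $A$.

Fix $(\alpha,d)$ and $U$ as above. Let $\cm$ be the stack of stable objects of degree $d$ with residue in $U$, with the centre $Z(G)$ removed from all automorphism groups \cite{ACV}. Let $\cm_\lambda$ be its fibre over $\lambda$. We use the following known facts.

\begin{proposition}\label{pr:moduli}
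The stack $\cm$ is an orbifold. It is smooth over $U$ of relative dimension $2N$ and has a relative symplectic form $\Omega$. The map $h:\cm\to A|_U$ is proper and its fibres have dimension at most $N$.
\end{proposition}

For the quasi-projective moduli space and the properness of $h$ see \cite[\S V]{Fa}, \cite{KSZ} and \cite{Su}; one passes to equivariant Higgs bundles on a Galois covering branched along $D$. The deformation complex with fixed residue is Serre self-dual under the Killing form. At a stable point its $\mathbb H^0$ vanishes, and hence so does its $\mathbb H^2$. This gives the smoothness and the form $\Omega$.

For the last assertion, work in the stack of all parabolic Higgs bundles. The fibre of $h$ over $0$ is the nilpotent cone in the cotangent stack of the stack of parabolic bundles. It is isotropic, by an argument that does not depend on the genus \cite{Fa,Gi,BKV}, and so has dimension at most $N$. Scaling $\phi$ to zero and using semicontinuity gives the same bound for every fibre.

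\paragraph{The Main Theorem.}\label{su:main}
Let $\theta$ be an automorphism of $G$ preserving the pinning. It determines a pinned automorphism of $\wh G$, also written $\theta$, such that the pairing of $\Lambda$ with $\wh\Lambda$ is invariant. Let $\zeta=e^{2\pi\ci\epsilon}$ be a root of unity, with $0\le\epsilon<1$, and set
\[
\sigma(E,\phi)=(\theta E,\ \zeta\,\theta\phi).
\]
The induced action on $\ft^n$ is by $\zeta\theta$, and the induced action on $A$ is the same for $G$ and for $\wh G$.

Suppose that $\alpha$ and $d$ are $\theta$-invariant and that $\sigma\lambda=\lambda$. We may take $U$ to be $\sigma$-invariant. Then $\sigma$ acts on $\cm$ and on $\cm_\lambda$, and $\sigma^*\Omega=\zeta\Omega$. So the definitions (\ref{eq:stringy}) and (\ref{eq:shift}) apply to $h:\cm_\lambda\to A_\lambda$.

\begin{theorem}\label{th:main}
Let $G$ be a connected complex semisimple group, let $\sigma$ be as above and let $\lambda\in\ft^n$ be fixed by $\sigma$. Let $(\alpha,d)$ and $(\wh\alpha,\wh d)$ be any weights and degrees for $G$ and $\wh G$ which are $\theta$-invariant and generic for $\lambda$. Then the following hold.
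\begin{enumerate}
\item The complexes $\cR_\sigma(\cm_\lambda)$ and $\cR_\sigma(\wh\cm_\lambda)$ on $A_\lambda^\sigma$ are isomorphic. In particular, for every $k$ there is an isomorphism
\[
H^k_\sigma(\cm_\lambda)\cong H^k_\sigma(\wh\cm_\lambda)
\]
which respects the perverse filtrations of the Hitchin maps.
\item If $\lambda=0$ then both sides are pure of weight $k$ and have the same Hodge numbers.
\end{enumerate}
\end{theorem}

Generic data exist in the cases of interest. If $\theta=1$ then general weights are generic for $\lambda=0$, whatever $\zeta$ may be. If $\zeta=-1$ and $\theta^2=1$ then the $\alpha_i$ and the $\lambda_i$ vary in the $+1$ and $-1$ eigenspaces of $\theta$ respectively. No $\chi\circ w_1$ vanishes on both eigenspaces, so (\ref{eq:wall}) has no solutions for general $(\alpha,\lambda)$.

\section{Integration on Twisted Forms}\label{se:int}

In this section $A$ is any smooth connected quasi-projective variety, and $h:\cm\to A$ and $\wh h:\wh\cm\to A$ are proper morphisms from orbifolds. An automorphism $\sigma$, with $\sigma^m\cong\mathrm{id}$, acts compatibly on all three. We write $E(Y)$ for the Hodge--Deligne polynomial, in $u$ and $v$, of a variety $Y$, and $Z_b$ for the fibre of a sector $Z$ over $b\in A^\sigma$. The rest of the section proves the following result.

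\begin{theorem}\label{th:abstract}
Suppose that
\begin{enumerate}
\item $\cm$ and $\wh\cm$ have volume forms $\omega$ and $\wh\omega$, each of which $\sigma^*$ multiplies by $e^{2\pi\ci c}$;
\item there is a $\sigma$-invariant open set $A^\circ\subset A$ whose preimages $\cm^\circ$ and $\wh\cm^\circ$ are dense and are abelian schemes over $A^\circ$, with $\sigma$-equivariant zero sections; and
\item $\wh\cm^\circ$ is $\sigma$-equivariantly isomorphic to the dual of $\cm^\circ$.
\end{enumerate}
Then $\cR_\sigma(\cm)\cong\cR_\sigma(\wh\cm)$. Moreover, for every $b\in A^\sigma$,
\begin{equation}\label{eq:E}
\sum_Z(uv)^{\delta(Z)}E(Z_b)=\sum_{\wh Z}(uv)^{\delta(\wh Z)}E(\wh Z_b).
\end{equation}
\end{theorem}

Note that $A^\circ$ need not meet $A^\sigma$.

\paragraph{Comparison of Volume Forms.}
Take a relatively ample line bundle on $\cm^\circ$ and form the product of its translates under $\sigma$. The resulting polarisation is a $\sigma$-equivariant isogeny $\psi:\cm^\circ\to\wh\cm^\circ$.

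\begin{lemma}\label{le:unit}
We have $\psi^*\wh\omega=(h^*f)\,\omega$, where $f$ is an invertible regular function on the whole of $A$.
\end{lemma}
\begin{proof}
The ratio $\psi^*\wh\omega/\omega$ is an invertible function on $\cm^\circ$, so it comes from an invertible function $f$ on $A^\circ$. Let $V\subset A$ be a relatively compact open set in the classical topology, and put $V^\circ=V\cap A^\circ$. Since $\wh h$ is proper,
\[
\int_{h^{-1}V^\circ}|h^*f|^2\,|\omega\wedge\overline\omega|=\deg\psi\int_{\wh h^{-1}V^\circ}|\wh\omega\wedge\overline{\wh\omega}|<\infty .
\]
A square-integrable holomorphic function extends across a nowhere dense analytic subset. Applying this in orbifold charts, we see that $h^*f$ is holomorphic on $\cm$. As $h$ is proper and surjective, the rational function $f$ is locally bounded on $A$, and so it is regular.

In the same way, the integral of $|\wh h^*f|^{-2}|\wh\omega\wedge\overline{\wh\omega}|$ over $\wh h^{-1}V^\circ$ equals $(\deg\psi)^{-1}$ times the volume of $h^{-1}V^\circ$. Hence $1/f$ is regular too.
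\end{proof}

\paragraph{Twisted Forms.}
Choose an integer $\nu$ divisible by $m|\Aut x|$ for every point $x$ of $\cm$ and of $\wh\cm$. Let $R\subset\C$ be a finitely generated ring containing $1/\nu$, $1/\deg\psi$ and $e^{2\pi\ci/\nu}$, over which all the objects above are defined. These include $\psi$, $f^{\pm1}$, the sectors and the eigenbundles of $\sigma_\gamma$. After localising $R$, all their properties of smoothness, properness, density and duality hold in every fibre. The stacks are tame, so their coarse spaces commute with base change.

Fix a homomorphism from $R$ to a finite field $k$ with $q$ elements. Until further notice all objects are over $k$. Let $\xi\in k$ be the image of $e^{2\pi\ci/\nu}$ and put
\[
F=k((t)),\quad O=k[[t]],\qquad F'=k((t^{1/\nu})),\quad O'=k[[t^{1/\nu}]].
\]
Let $\tau$ be the generator of $\mathrm{Gal}(F'/F)$ with $\tau(t^{1/\nu})=\xi^{-1}t^{1/\nu}$. Give $F'$ the absolute value with $|t|=q^{-1}$, and give $F$ the Haar measure for which $O$ has volume 1.

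For a smooth quasi-projective $k$-variety $Y$ on which $\sigma$ acts, define
\[
Y^{\mathrm{tw}}=\{y\in Y(F'):\ \tau y=\sigma y\}.
\]
By Galois descent this is the set of $F$-points of an $F$-form of $Y$, so it is an $F$-analytic manifold of dimension $\dim Y$. A volume form $\omega$ on $Y$ restricts to an $F'$-valued analytic form on $Y^{\mathrm{tw}}$, and so defines a measure $|\omega|$.

For $b\in A^\sigma(k)$, let $A(b)$ be the set of points of $(A^\circ)^{\mathrm{tw}}$ which lie in $A(O')$ and reduce to $b$. Let $\cm(b)\subset(\cm^\circ)^{\mathrm{tw}}$ be the preimage of $A(b)$, and define $\wh\cm(b)$ likewise.

\paragraph{The Volume of a Twisted Form.}
The next result is a twisted version of the orbifold formula of \cite{DL,Ya,GWZ2}.

\begin{proposition}\label{pr:volume}
For every $b\in A^\sigma(k)$,
\[
\int_{\cm(b)}|\omega|=q^{-\dim\cm}\sum_Zq^{\age(Z)}\,\#Z_b(k).
\]
\end{proposition}
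\begin{proof}
We first construct a specialisation map. A point $y\in\cm(b)$ is fixed by $\tau^m$, so it is defined over $k((t^{1/m}))$. We apply to $h$ the valuative criterion for proper morphisms of tame stacks \cite{BV}. It says that, for some $e$, the point $y$ extends to a representable morphism from the $e$th root stack of $\mathrm{Spec}\,k[[t^{1/m}]]$, with no extension of the residue field. By representability $\mu_e$ embeds in an automorphism group of $\cm$, so $me$ divides $\nu$. Hence $y$ extends to a point $\tilde y\in\cm(O')$.

Since $\cm$ has finite diagonal, isomorphisms between $O'$-points extend uniquely from $F'$. So $\tilde y$ is unique up to a unique isomorphism, and the equality $\sigma y=\tau y$ extends to an isomorphism $\sigma\tilde y\to\tau\tilde y$. Now $\tau$ acts trivially on the residue field. Restricting to the closed point therefore gives a pair $\mathrm{sp}(y)=(x,\gamma)\in\Fix(\sigma)(k)$ lying over $b$.

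Next fix such a pair $(x,\gamma)$. The universal deformation space of $x$ is $\mathrm{Spf}\,k[[z_1,\dots,z_{\dim\cm}]]$. The order of $\sigma_\gamma$ divides $\nu$, so we may choose the coordinates with
\[
z_j\circ\sigma_\gamma=\xi^{\nu\eta_j}z_j .
\]
An $O'$-point of $\cm$, together with an identification of its reduction with $x$, is the same thing as a vector $z$ with entries in the maximal ideal of $O'$. There is an isomorphism $\sigma\tilde y\to\tau\tilde y$ reducing to $\gamma$ if and only if $\tau z_j=\xi^{\nu\eta_j}z_j$ for all $j$. This holds exactly when $z$ lies in the box
\[
Q=\prod_j t^{1-\eta_j}O .
\]
In these coordinates $\omega$ is an invertible power series times $dz_1\wedge dz_2\wedge\cdots$. So $Q$ has volume
\[
\prod_jq^{\eta_j-1}=q^{\age(Z)-\dim\cm},
\]
where $Z$ is the sector of $(x,\gamma)$.

As $\cm^\circ$ is dense, the points of $Q$ whose generic fibre is outside $\cm^\circ$ are zeros of a non-zero power series. They form a set of measure zero. The rest of $Q$ maps onto $\mathrm{sp}^{-1}(x,\gamma)$ by a local isomorphism which preserves the measure. A fibre of this map is the set of identifications of $\mathrm{sp}(y)$ with $(x,\gamma)$, because $\tilde y$ has no non-trivial automorphisms. Therefore
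\[
\int_{\mathrm{sp}^{-1}(x,\gamma)}|\omega|=\frac{q^{\age(Z)-\dim\cm}}{\#\Aut(x,\gamma)(k)} .
\]
Finally we sum over the isomorphism classes of $(x,\gamma)$. Over a finite field, the points of a Deligne--Mumford stack above a given point of the coarse space have total mass 1. This gives the formula.
\end{proof}

\paragraph{Dual Fibres.}
To compare the two volumes we quote \cite[Proposition 2.2]{GWZ2}.

\begin{proposition}[Groechenig--Wyss--Ziegler]\label{pr:gwz}
Let $P$ and $\wh P$ be dual abelian varieties over $F$, and let $\psi:P\to\wh P$ be an isogeny of degree prime to $q$. Then $\int_{P(F)}|\psi^*\varpi|=\int_{\wh P(F)}|\varpi|$ for every form $\varpi$ of top degree on $\wh P$.
\end{proposition}

\begin{corollary}\label{co:count}
For every $b\in A^\sigma(k)$,
\[
\sum_Zq^{\delta(Z)}\,\#Z_b(k)=\sum_{\wh Z}q^{\delta(\wh Z)}\,\#\wh Z_b(k).
\]
\end{corollary}
\begin{proof}
Since $\sigma$ preserves the zero sections it preserves the group laws. It also respects the duality and commutes with $\psi$. So the twisted forms of $\cm^\circ$ and $\wh\cm^\circ$ are dual abelian schemes over the twisted form of $A^\circ$, and $\psi$ descends to an isogeny between them. In particular the fibres of $\cm(b)$ and $\wh\cm(b)$ over $b'\in A(b)$ are the groups $P(F)$ and $\wh P(F)$, for a pair of dual abelian varieties over $F$.

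Choose a volume form $\omega_A$ on a neighbourhood of $b$ in $A$. The fibres then carry the forms $\omega/h^*\omega_A$ and $\wh\omega/\wh h^*\omega_A$, each of which is a constant in $F'$ times a form defined over $F$. By Lemma \ref{le:unit}, $\psi$ pulls back the second to $f(b')$ times the first. We have $|f(b')|=1$, because $b'\in A(O')$ and $f$ is invertible on $A$. So the two fibres have the same volume, by Proposition \ref{pr:gwz}.

By Fubini's theorem $\cm(b)$ and $\wh\cm(b)$ have the same volume. Now apply Proposition \ref{pr:volume} and multiply by $q^{\dim\cm-c}$.
\end{proof}

We can now prove Theorem \ref{th:abstract}. Given a complex point $b$ of $A^\sigma$, enlarge $R$ so that $b$ is defined over it. Corollary \ref{co:count} holds for every homomorphism from $R$ to a finite field. By a theorem of Katz \cite[Appendix]{HRV}, virtual varieties over $R$ with the same number of points for all such homomorphisms have the same Hodge--Deligne polynomial. This proves (\ref{eq:E}).

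For the statement about complexes, consider on $A^\sigma_k$ the $\ell$-adic complex
\[
\cR_k=\bigoplus_ZRh_{Z*}\overline{\Q}_\ell(-\delta(Z))[-2\delta(Z)]
\]
and its analogue $\wh\cR_k$. The sectors have finite quotient singularities and the maps $h_Z$ are proper, so both complexes are pure of weight 0. By Corollary \ref{co:count} they have the same traces of Frobenius over every finite extension of $k$. They therefore have the same class in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{La}.

The $i$th perverse cohomology sheaf of either complex is pure of weight $i$. Separating the weights, we see that the $i$th perverse cohomology sheaves have the same composition factors. Over $\overline k$ these sheaves are semisimple, and each complex is the sum of its shifted perverse cohomology sheaves \cite[5.3.8, 5.4.4, 5.4.5]{BBD}. Hence $\cR_k\cong\wh\cR_k$ over $\overline k$.

For $R$ large enough, the specialisation functor of \cite[\S6.1]{BBD} from $\C$ to $\overline k$ commutes with our finitely many direct images and is fully faithful on the category that they generate. Identifying $\overline\Q_\ell$ with $\C$, we obtain $\cR_\sigma(\cm)\cong\cR_\sigma(\wh\cm)$. This completes the proof of Theorem \ref{th:abstract}.

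\section{The Hitchin Map}\label{se:hit}

We return to the notation of \S\ref{se:higgs}. In this section we verify the hypotheses of Theorem \ref{th:abstract} and deduce Theorem \ref{th:main}.

\paragraph{Generic Fibres.}
A point $b=(a,\lambda)$ of $A$ defines a \de{cameral curve} $\pi:X_a\to X$ in the total space of $\ft\otimes L$. It is a $W$-covering, branched at the zeros of the discriminant of $a$. Let $A^\circ$ be the set on which these zeros are simple and lie outside $D$.

\begin{lemma}\label{le:cameral}
The set $A^\circ$ is open, non-empty and $\sigma$-invariant. For $b\in A^\circ$ the curve $X_a$ is smooth and connected. The stabiliser of each ramification point is generated by a reflection $s_\beta$, and every root $\beta$ occurs.
\end{lemma}
\begin{proof}
We have $\deg L^{e_j}\ge2(2g-2+n)\ge2g$, so each $L^{e_j}$ is generated by its sections. The discriminant hypersurface in $\fc$ is reduced. By Bertini's theorem a general $a$ meets it transversally, at smooth points and away from $D$. This shows that $A^\circ$ is non-empty. It also shows that $X_a$ is smooth and that its stabilisers are as stated.

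The ring $\C[\ft]$ is a free graded module over $\C[\ft]^W$, with a single generator in degree zero. So $\pi_*\co$ is the sum of $\co$ and negative powers of $L$, and $X_a$ is connected. Finally, the product of the roots in a $W$-orbit gives a section of a positive power of $L$, and this must vanish somewhere.
\end{proof}

Let $b\in A^\circ$. Each $\lambda_i$ is then regular, so the reductions to $B$ are determined by $\phi$ and $\lambda$. An invariant parabolic reduction would disconnect $X_a$, so every Higgs bundle over $b$ is stable, for any weights. The differential of the discriminant vanishes at every irregular element of the Lie algebra, so $\phi$ is everywhere regular.

We can therefore use the description of regular Higgs bundles in \cite{DG} (see also \cite[\S2]{Ngo}). Working in the classical topology, define two sheaves on $X$:
\[
\fj=(\pi_*(\ft\otimes\co))^W,\qquad
J=\{f\in(\pi_*T(\co))^W:\ \beta(f(y))=1\text{ whenever }s_\beta y=y\}.
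\]

\begin{proposition}[Donagi--Gaitsgory]\label{pr:dg}
The regular $L$-valued $G$-Higgs bundles with invariants $a$ form a gerbe on $X$ with band $J$. So their isomorphism classes, if there are any, form a torsor under $H^1(X,J)$, and each has automorphism group $H^0(X,J)$.
\end{proposition}

By Lemma \ref{le:cameral} we have $H^0(X,\fj)=\ft^W=0$ and $H^0(X,J)=Z(G)$. In particular $\cm$ is a scheme over $A^\circ$.

\paragraph{An Equivariant Section.}
It is here that the presence of a marked point matters.

\begin{lemma}\label{le:section}
In every degree $d$ the Hitchin map has a section over $A^\circ$. If $d$ is $\theta$-invariant then the section can be chosen $\sigma$-equivariant.
\end{lemma}
\begin{proof}
Let $\rho$ be half the sum of the positive coroots. It is a cocharacter of the adjoint group $G_{\ad}$, and $2\rho$ lies in the coroot lattice. The Kostant slice of the pinning assigns to $a$ a Higgs field $\phi_a$ on the $G_{\ad}$-bundle induced from $L$ by $\rho$, as in \cite{Hi92}. Fix a square root $K^{1/2}$. Over $X\setminus D$ this bundle lifts to the $G$-bundle induced from $K^{1/2}$ by $2\rho$.

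On the formal neighbourhood of $p_i$ there is a unique reduction to the maximal torus for which $\phi_a$ is $\ft$-valued with residue $\lambda_i$. We can twist this reduction by $\co(p_i)$ along any cocharacter $\mu_i$ of the adjoint torus. This gives a new $G_{\ad}$-Higgs bundle over the same point $b$, depending algebraically on $b$.

Let $\mu\in\Lambda$ be the smallest dominant cocharacter in the class $d$. Take $\mu_1=\mu-\rho$, and $\mu_i=-\rho$ for $i>1$. The obstruction to extending the lift to $G$ across $p_i$ is the class of $\rho+\mu_i$ modulo $\Lambda$, which vanishes. We thus obtain a $G$-Higgs bundle. Its degree is the class of $(2g-2+n)\rho+\sum\mu_i=(g-1)2\rho+\mu$ modulo the coroot lattice, which is $d$.

If $d$ is $\theta$-invariant then so is $\mu$, and the whole construction commutes with $\theta$. The constant automorphism $\rho(\zeta)$ carries $\zeta\phi_a$ to $\phi_{\zeta a}$. It lifts to $G$ and respects the reductions at the $p_i$, so it extends to the modified bundles. Hence the section commutes with $\sigma$.
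\end{proof}

\paragraph{Duality.}
Fix $b\in A^\circ$ and consider the complex, in degrees 0 and 1,
\[
\ck=\big[\ \fj\xrightarrow{\ \exp2\pi\ci\ }J\ \big].
\]
Let $\jmath$ be the inclusion of the complement of the branch points. On that complement $\ck$ is the local system $\Lambda_a$ associated to $X_a$ and the $W$-module $\Lambda$. At a branch point $x$ with reflection $s=s_\beta$, the stalk of $R^1\jmath_*\Lambda_a$ is $\Lambda/(1-s)\Lambda=\Lambda/\beta(\Lambda)\beta^\vee$.

\begin{lemma}\label{le:triangle}
There is a distinguished triangle
\[
\ck\longrightarrow R\jmath_*\Lambda_a\longrightarrow\bigoplus_x(\Lambda/\Z\beta^\vee)_x[-1]\longrightarrow ,
\]
in which the second map is the natural surjection on $R^1\jmath_*\Lambda_a$. Moreover $R\mathcal Hom(\ck,\Z)\cong\wh\ck$, by an isomorphism extending the duality between $\Lambda_a$ and $\wh\Lambda_a$.
\end{lemma}
\begin{proof}
Take a coordinate $z$ on $X_a$ above $x$, with $s$ acting by $z\mapsto-z$. The kernel of the exponential at $x$ consists of the constants in $\Lambda^s$. So the natural map $\ck\to R\jmath_*\Lambda_a$ is an isomorphism on $\mathcal H^0$.

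Write a germ of $J$ as $\exp2\pi\ci v(z)$, with $v$ holomorphic and $\ft$-valued. Then $v(-z)-sv(z)$ lies in $\Lambda$ and so is constant. Putting $z=0$ gives
\[
v(-z)-sv(z)=\beta(v(0))\,\beta^\vee .
\]
Up to sign, this represents the image of the germ in $\Lambda/(1-s)\Lambda$. The condition defining $J$ says that $\beta(v(0))\in\Z$, and constant $v$ give every integer. The germ is the exponential of a germ of $\fj$ exactly when adding an element of $\Lambda$ makes $v$ equivariant, that is, exactly when its image vanishes. So $\mathcal H^1(\ck)_x$ maps isomorphically onto $\Z\beta^\vee/\beta(\Lambda)\beta^\vee$. This gives the triangle.

It follows that the stalk and the costalk of $\ck$ at $x$ are
\[
[\Lambda\xrightarrow{\beta}\Z]\quad\text{(in degrees 0 and 1)}\qquad\text{and}\qquad(\Lambda/\Z\beta^\vee)[-2].
\]
Put $\ck'=R\mathcal Hom(\ck,\Z)$. Verdier duality exchanges stalks and costalks, so those of $\ck'$ are $[\wh\Lambda\xrightarrow{\beta^\vee}\Z]$ and $(\wh\Lambda/\Z\beta)[-2]$. Hence $\ck'\to R\jmath_*\wh\Lambda_a$ is an isomorphism on $\mathcal H^0$. On $\mathcal H^1$ it is injective, with image a subgroup of $\wh\Lambda/\beta^\vee(\wh\Lambda)\beta$ of order $[\Z:\beta^\vee(\wh\Lambda)]$.

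The torsion subgroup of $\wh\Lambda/\beta^\vee(\wh\Lambda)\beta$ is cyclic. So the only subgroup of that order is $\Z\beta/\beta^\vee(\wh\Lambda)\beta$. Thus $\ck'$ sits in the same triangle as $\wh\ck$.
\end{proof}

\begin{proposition}\label{pr:dual}
Suppose that $d$ and $\wh d$ are $\theta$-invariant. Over a dense $\sigma$-invariant open subset of $A^\circ$, the stacks $\cm$ and $\wh\cm$ are dual abelian schemes. The zero sections and the duality are $\sigma$-equivariant.
\end{proposition}
\begin{proof}
We have $H^0(X,\ck)=0$ and an exact sequence
\[
0\to Z(G)\to H^1(X,\ck)\to H^1(X,\fj)\to H^1(X,J)\to H^2(X,\ck)\to0 .
\]
So $Z(G)$ is the torsion subgroup of $H^1(X,\ck)$. Write $H_b$ for the quotient by it.

Since $\ck\otimes\Q=(\pi_*\Lambda_\Q)^W$, the group $H_b$ is a lattice in $H^1(X_a,\Lambda_\Q)^W$. Its map to $H^1(X,\fj)=H^1(X_a,\ft\otimes\co)^W$ is the projection given by the Hodge decomposition of $X_a$. So the identity component $H^1(X,\fj)/H_b$ of $H^1(X,J)$ is an abelian variety.

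By Lemma \ref{le:triangle} and Poincar\'e--Verdier duality,
\[
R\Gamma(X,\wh\ck)\cong R\Hom(R\Gamma(X,\ck),\Z)[-2],
\]
and similarly with $G$ and $\wh G$ exchanged. This has two consequences. First, $H_b$ and $\wh H_b$ are dual lattices under the cup product on $X_a$ divided by $|W|$. Second, $H^2(X,\ck)$ is the character group of the torsion subgroup $Z(\wh G)$ of $H^1(X,\wh\ck)$, and so has order $|\pi_1(G)|$.

Thus the torsor of Proposition \ref{pr:dg} has $|\pi_1(G)|$ components. The degree is constant on each component, and every degree occurs by Lemma \ref{le:section}. So each degree occurs on exactly one component, and the fibre of $\cm$ over $b$ is a torsor under $H^1(X,\fj)/H_b$.

Shrink $A^\circ$ invariantly so that it lies over $U$ and both Hitchin maps are smooth over it. With the sections of Lemma \ref{le:section} they are then abelian schemes, with first homology $H_b$ and $\wh H_b$. The perfect pairing between these lattices is locally constant in $b$ and is a pairing of Hodge structures.

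The pairing is also $\sigma$-invariant. Indeed $\sigma$ acts on the lattices through the isomorphism $\zeta\theta:X_a\to X_{\sigma a}$, which is the same for both groups, and through the actions of $\theta$ on $\Lambda$ and $\wh\Lambda$, which are dual. Finally, the functor from abelian schemes over a smooth variety to variations of integral Hodge structure is fully faithful \cite[4.4.3]{De}. So the pairing gives the required equivariant duality.
\end{proof}

\paragraph{Proof of the Main Theorem.}
Choose one $\sigma$-invariant neighbourhood $U$ of $\lambda$ for both groups. We apply Theorem \ref{th:abstract} to $\cm$ and $\wh\cm$ over $A|_U$.

Let $d\lambda$ be a constant volume form on $\ft^n$. Then $\Omega^N\wedge d\lambda$ and $\wh\Omega^N\wedge d\lambda$ satisfy the first hypothesis, with $c=N\epsilon+\age(\sigma|_{\ft^n})$. By Proposition \ref{pr:moduli}, every component of $\cm$ or $\wh\cm$ has dimension $\dim A+N$ and has fibres of dimension at most $N$. So every component dominates $A$, and the preimage of a dense open set is dense. The other two hypotheses now follow from Proposition \ref{pr:dual}.

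We conclude that $\cR_\sigma(\cm)\cong\cR_\sigma(\wh\cm)$. At a point of $\cm_\lambda$, the tangent space of $\cm$ is an extension of $\ft^n$ by that of $\cm_\lambda$. So each sector of $\cm$ meets $\cm_\lambda$ in a union of sectors with the same shift. Restricting to $A_\lambda^\sigma$ and using proper base change, we obtain part 1.

Now let $\lambda=0$. The group $\C^*$ acts on each sector $Z$ of $\cm_0$ by scaling $\phi$, and it contracts $A_0^\sigma$ to the origin. Since $h_Z$ is proper, restriction to the fibre $Z_0$ over the origin is an isomorphism $H^k(Z)\to H^k(Z_0)$. The left side has weights at least $k$, because $Z$ has finite quotient singularities. The right side has weights at most $k$, because $Z_0$ is compact. So both are pure, and the Hodge numbers of $H^*_\sigma(\cm_0)$ can be read from $\sum_Z(uv)^{\delta(Z)}E(Z_0)$. Part 2 follows from (\ref{eq:E}) with $b=0$. \ \rule{6pt}{6pt}

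\section{Real Representations}\label{se:rep}

Throughout this section $\zeta=-1$ and $\theta^2=1$.

\paragraph{Sectors and Real Forms.}
We recall how the fixed stack is read in terms of representations. This dictionary played no part in the proofs above.

Take $\alpha$ general and $\lambda$ imaginary with respect to $\Lambda$. Non-abelian Hodge theory \cite{Si,BGM} identifies $\cm_\lambda$ with the space of irreducible representations $\varrho:\pi_1(X\setminus D)\to G$ of the given topological type and with given regular semisimple conjugacy classes at the punctures. The class at $p_i$ has elliptic part $\exp(2\pi\ci\alpha_i)$, and its hyperbolic part is determined by $\lambda_i$. For $\lambda=0$ these are representations of a Fuchsian group with prescribed rotation numbers.

The involution $\sigma$ becomes composition with $\kappa_0$, the product of $\theta$ and the compact conjugation of $G$ (compare \cite{GR}). So a point of $\Fix(\sigma)$ is a $G$-conjugacy class of pairs $(\varrho,\kappa)$, where $\kappa$ is an antiholomorphic automorphism of $G$ in the inner class of $\kappa_0$ which fixes the image of $\varrho$.

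When $\kappa^2=1$ the representation takes values in the real form $G^\kappa$. We call the union of the sectors belonging to one real form its \de{character variety}. These sectors are Lagrangian and have shift zero, and every real form of $G$ arises for some $\theta$. On the remaining sectors $\kappa^2$ is conjugation by a non-central element of finite order which centralises $\varrho$. They are the real counterparts of the twisted sectors of \cite{HT}.

For example, when $G=Sp_{2r}(\C)$, Theorem \ref{th:main} compares $Sp_{2r}(\R)$ and the groups $Sp(p,q)$ with the groups $SO(p,q)$ for $p+q=2r+1$. The number of real forms on the two sides is in general different, so there is no matching of the real forms one at a time.

Since the data on the two sides of the theorem are independent, we can fix them for $\wh G$ and vary them for $G$.

\begin{corollary}\label{co:indep}
Let $\theta=1$ and $\lambda=0$. The Hodge numbers of $H^*_\sigma(\cm_0)$ do not depend on the degree or on the generic weights. In particular the Betti numbers of the union of the $SU(p,q)$-character varieties with $p+q=r$, and so the number of its components, are independent of the generic rotation numbers.
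\end{corollary}

\paragraph{Special Linear Groups.}
Let $G=SL_r(\C)$. Stable Higgs bundles then have only scalar automorphisms, so $M=\cm_\lambda$ is a manifold and $H^*_\sigma(M)=H^*(M^\sigma)$. For $\wh G=PGL_r(\C)$ take the same weights and degree 0. Then $\wh\cm_\lambda\cong[M/\Gamma]$, where $\Gamma\cong(\Z/r)^{2g}$ is the group of line bundles of order dividing $r$. (The Killing form rescales $\lambda$, and we undo this by rescaling $\phi$.)

\begin{corollary}\label{co:split}
Let $r\ge4$ be even and let $\theta$ be the non-trivial diagram automorphism. For generic data, the union of the character varieties of $SL_r(\R)$ and $SL_{r/2}(\mathbb H)$ has the same ordinary Betti numbers as the union of those of $PGL_r(\R)$ and $PGL_{r/2}(\mathbb H)$, in degree 0.
\end{corollary}
\begin{proof}
Here $\theta E$ is the dual of $E$, so $\sigma\gamma\sigma^{-1}=\gamma^{-1}$ for $\gamma\in\Gamma$. Therefore $(\gamma\sigma)^2=1$. So every sector of $[M/\Gamma]$ belongs to a real form and has shift zero. Now apply Theorem \ref{th:main}.
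\end{proof}

For the rest of the paper $\theta=1$ and $\lambda=0$. Then $M^\sigma$ is the union of the $SU(p,q)$-character varieties with $p+q=r$, and $\Gamma$ commutes with $\sigma$. The \de{variant} part of $H^*(M^\sigma)$ is the sum of the non-trivial eigenspaces of $\Gamma$; write $P^{\mathrm{var}}(t)$ for its Poincar\'e polynomial. The sectors of $[M/\Gamma]$ with $\gamma=1$ account for the invariant part. So Theorem \ref{th:main} reads
\begin{equation}\label{eq:variant}
P^{\mathrm{var}}(t)=\sum_{\gamma\ne1}\ \sum_{Z\subset M^{\gamma\sigma}/\Gamma}t^{2\delta(Z)}P(Z,t).
\end{equation}

For prime $r$ the right-hand side can be computed. Suppose that $r$ is odd, and consider the tournament on $\Z/r$ with an arrow from $y$ to $y+j$ whenever $0<j<r/2$. For a total ordering $w$ of $\Z/r$, let $\iota(w)$ be the number of arrows which increase with respect to $w$. Put
\[
T_r(x)=\sum_wx^{\iota(w)} .
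\]
For instance $T_3(x)=3x+3x^2$.

\begin{theorem}\label{th:prime}
Let $r$ be an odd prime and let $g\ge1$. For any generic weights, the variant cohomology of the union of the $SU(p,q)$-character varieties with $p+q=r$ has Poincar\'e polynomial
\[
P^{\mathrm{var}}(t)=\frac{r^{2g}-1}{r}\ t^{r(r-1)(g-1)}\,(1+t)^{2(r-1)(g-1)}\ T_r(t^2)^n .
\]
\end{theorem}
\begin{proof}
Fix $\gamma\ne1$ and let $\pi:Y\to X$ be the associated unramified cyclic covering. As $r$ is odd, $M^{\gamma\sigma}=M^\gamma\cap M^\sigma$.

As in \cite{NR,HT,GO}, a point of $M^\gamma$ is the direct image of a pair $(\mathcal L,\varphi)$ on $Y$. Here $\mathcal L$ is a line bundle of trivial norm and $\varphi$ is a holomorphic 1-form of trace zero. The flag at $p_i$ is given by an ordering $w_i$ of $\pi^{-1}(p_i)$. All such data occur: the direct image becomes polystable on $Y$, so it is semistable and hence stable. Two sets of data give the same point exactly when they differ by a deck transformation.

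The deck group acts freely on the orderings, so the point is fixed by $\sigma$ if and only if $\varphi=0$. The group $\Gamma$ acts on the kernel of the norm by translations, and transitively on its components \cite{NR,HT}. Hence $M^{\gamma\sigma}/\Gamma$ is a disjoint union of abelian varieties of dimension $(r-1)(g-1)$, one for each deck orbit of $(w_1,\dots,w_n)$.

It remains to find the shifts. At such a point the tangent space is $V\oplus V^*$, where $V$ is $H^1$ of the sheaf of trace-free parabolic endomorphisms. The involution $\sigma$ acts by $1$ on $V$ and by $-1$ on $V^*$. For a suitable generator $\mathsf d$ of the deck group, $\gamma$ acts by $e^{2\pi\ci j/r}$ on the $j$th summand of
\[
\mathrm{End}(\pi_*\mathcal L)=\bigoplus_{j=0}^{r-1}\pi_*\mathcal Hom(\mathcal L,\mathsf d^{j*}\mathcal L).
\]
Order each $\pi^{-1}(p_i)$ so that the subspaces of the flag correspond to final segments. A parabolic endomorphism in the $j$th summand must then vanish at each $y\in\pi^{-1}(D)$ with $\mathsf d^jy<y$. Let $c_j$ be the number of such $y$.

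For $j\ne0$ the $j$th summand has no parabolic sections, by stability. So Riemann--Roch on $Y$ gives $\dim V_j=r(g-1)+c_j$. The eigenvalues of $\gamma\sigma$ on $V_j$ and $V_j^*$ are $e^{2\pi\ci j/r}$ and $-e^{-2\pi\ci j/r}$. Their arguments lie in $(\pi,2\pi)$ exactly when $j>r/2$. By (\ref{eq:shift}),
\[
\delta=\sum_{j>r/2}\dim V_j=\tfrac12r(r-1)(g-1)+\sum_i\iota(w_i).
\]
Now sum over $(w_1,\dots,w_n)$, divide by the order $r$ of the deck group, and sum over the $r^{2g}-1$ choices of $\gamma$ in (\ref{eq:variant}).
\end{proof}

\paragraph{The Case of Rank 2.}\label{su:two}
We end by computing both sides of (\ref{eq:variant}) directly for $r=2$ and $g\ge1$.

By \cite[\S6]{NS}, $M^\sigma$ consists of the moduli space of stable bundles together with the $SL_2(\R)$-components. The first has no variant cohomology. Each of the others is a vector bundle over a $2^{2g}$-fold covering of a symmetric product $S^kX$. Its variant cohomology lies in degree $k$ and has dimension $(2^{2g}-1)\binom{2g-2}{k}$ \cite{Hi87}. The inequalities of \cite{NS} allow exactly $2^{n-1}$ components for each $k$ with $0\le k\le2g-2$. Hence
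\[
P^{\mathrm{var}}(t)=(2^{2g}-1)\,2^{n-1}(1+t)^{2g-2}.
\]

On the other side, $M^{\gamma\sigma}/\Gamma$ consists of the $PGL_2(\R)$-representations with first Stiefel--Whitney class $\gamma$. A point of $M^{\gamma\sigma}$ is given by a line bundle of fixed norm on the double covering $Y$, an ordering of each $\pi^{-1}(p_i)$, and a Higgs field in the summand $j=1$. The Higgs field is a section of a line bundle on $Y$ of degree $\deg K_Y+n$, so the Higgs fields form a vector bundle. There are therefore $2^{n-1}$ sectors for each $\gamma\ne1$. Each has shift zero and retracts onto an abelian variety of dimension $g-1$. The total is again $(2^{2g}-1)\,2^{n-1}(1+t)^{2g-2}$.

So the extra cohomology of the coverings found by Nasatyr and Steer is mirror to the cohomology of the spaces of representations that reverse the orientation of the hyperbolic plane.

\end{document}
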